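# Optimal Shrinkage of Eigenvalues and the Sharp Sample Complexity of Quantum State Tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning a quantum state of dimension $d$ and rank $r$ to infidelity $\varepsilon$ is known to take of order $rd/\varepsilon$ copies. We find the constant. As $d\to\infty$ and $\varepsilon\to0$, there is a sharp threshold at $r(2d-r)/(2\varepsilon)$ copies, for every rank. Above it an explicit estimator succeeds with probability tending to one. Below it every measurement fails with probability tending to one on some states. For unrestricted states the threshold is $d^2/(2\varepsilon)$, half the guarantee obtained from random purification.

The method is that of optimal eigenvalue shrinkage in the spiked covariance model: keep the empirical eigenvectors, bring truth and estimate to a common normal form, and choose the eigenvalues to suit the loss. When $r=o(d)$ it gives the thresholds for both infidelity and trace distance without requiring $\varepsilon\to0$. At fixed rank it gives explicit loss-dependent shrinkers that are asymptotically optimal among all measurements.

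## 1 Introduction

An experimenter holds $n$ copies of an unknown state $\rho$, a positive semidefinite $d$-by-$d$ matrix with trace one and rank at most $r$. She may apply any measurement (POVM) to $\rho^{\otimes n}$, and must report a state $\sigma$. The two customary losses are infidelity and trace distance:

$$
L^F=1-F,\quad F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1^2,\qquad\qquad L^T=\tfrac12\|\rho-\sigma\|_1 .
$$

Work on this problem falls into two groups. The first seeks exact constants. Hayashi [2] solved the pure state case $r=1$. For mixed states there are sharp local and large-deviation results when $d$ is fixed and $n\to\infty$ [4, 5, 7, 14]. The second group lets $d$ grow and seeks orders of magnitude. Beginning with [8, 9], it established that $\Theta(rd/\varepsilon)$ copies are needed for infidelity $\varepsilon$, and $\Theta(rd/\varepsilon^2)$ for trace distance $\varepsilon$ [10, 11, 12, 13].

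To our knowledge, the leading constant for mixed states in high dimensions has remained open. So has the question of which measurement attains it. Harrow's suggestion that Keyl's measurement [4] might be the optimal one is recorded in [12], with the comment that it is unclear how to formulate this.

For covariance matrices, Donoho, Gavish and Johnstone [1] obtained exact answers from a simple idea. Sample eigenvectors miss their targets by predictable angles. Truth and estimate then split into common $2$-by-$2$ blocks, and a scalar minimization gives the best eigenvalues for each loss. This paper carries that idea to tomography.

### 1.1 Estimating a state in high dimensions

Keyl's measurement plays the role of the sample eigendecomposition. Its outcome is a partition $\lambda_1\ge\dots\ge\lambda_d\ge0$ of $n$ and a unitary matrix $V=[v_1\cdots v_d]$. We study estimators

$$
\hat\rho=\sum_i q_i(\lambda)\,v_iv_i^\dagger . \tag{1.1}
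$$

Keyl's own choice is $q_i=\lambda_i/n$. The analogue of the spiked model consists of two assumptions.

- **[Asy($\gamma$)]** $n\to\infty$ and $d/n\to\gamma\in(0,\infty)$.
- **[Spike($p$)]** $\rho=\sum_{i\le r}p_iu_iu_i^\dagger$ with orthonormal $u_i$, where $r$ and $p_1>\dots>p_r>0$ are fixed.

Two phenomena govern this model.

*a. Eigenvalues are consistent.* We have $\lambda_i/n\to p_i$ in probability. This is the theorem of Keyl and Werner [3], since the law of $\lambda$ does not depend on $d$.

*b. Eigenvectors are not.* Lemma 4 shows that $|\langle u_i,v_j\rangle|^2\to\delta_{ij}\,p_i/(p_i+\gamma)$.

*Optimal shrinkers.* Because of (b), the consistent eigenvalues are the wrong ones to use. The optimal choices for the two losses are

$$
q_i^F\propto\frac{\lambda_i^2}{\lambda_i+d},
\qquad\qquad
q_i^T=\frac{\lambda_i\,\big(\lambda_i-d+2\kappa\sqrt{\lambda_id}\,\big)_+}{n(\lambda_i+d)}, \tag{1.2}
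$$

with the proportionality constant and $\kappa$ fixed by $\sum q_i=1$. No other measurement does better, even one designed with knowledge of $p$ (Theorems 1 and 2).

*Arbitrary rank.* Put

$$
K=\sum_{i\le r}(d-i)=\frac{r(2d-r-1)}2,\qquad D=2rd-r^2-1 .
$$

The number $D$ is the real dimension of the set of rank-$r$ states. Theorem 3 gives, for all $n,d,r$, an estimator with

$$
\mathbb E\,L^F\le \frac{D}{2n+D}.
$$

*Thresholds.* Fix $\delta\in(0,1)$. Let $n^F$ be the least $n$ for which some estimator has $\Pr(L^F\le\varepsilon)\ge1-\delta$ for all states of rank at most $r$, and define $n^T$ likewise. Our main result, Theorem 4, says that as $d\to\infty$ with $\varepsilon$ bounded away from 1,

$$
n^F\sim\frac{r(2d-r)}{2}\cdot\frac{1-\varepsilon}{\varepsilon}\qquad\text{if }\varepsilon\to0\text{ or }r/d\to0, \tag{1.3}
$$

$$
n^T\sim rd\cdot\frac{1-\varepsilon^2}{\varepsilon^2}\qquad\text{if }r/d\to0. \tag{1.4}
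$$

Neither formula involves $\delta$. Both are attained by Keyl's measurement, with the eigenvalues

$$
q_i=\frac{\lambda_i+d-i}{n+K}\quad(i\le r),\qquad q_i=0\quad(i>r). \tag{1.5}
$$

### 1.2 Four observations

**[Obs. 1]** *Block form.* At low rank, the state and the estimate (1.1) split asymptotically into $2$-by-$2$ blocks, as in [1]. An arbitrary estimate can be brought to the same form by a channel, at negligible cost (Lemma 2).

**[Obs. 2]** *The angles cannot be improved.* With all but one direction of $\rho$ revealed, what remains is a pure state problem, which can be solved exactly (Lemma 5).

**[Obs. 3]** *Triangular form.* At high rank the blocks interact, but a Cholesky factorization still bounds the fidelity through a sum of scalar terms (Lemma 1). For the weights (1.5), these are exactly the terms in the branching rule of the symmetric group (Theorem 3).

**[Obs. 4]** *Spread spectra are least favorable.* If most pairs of eigenvalues have a large ratio, then nearly every one of the $K$ complex rotation parameters costs $1/n$ in infidelity (Proposition 2).

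### 1.3 Plan of the paper

Section 2 contains the deterministic reductions. Section 3 derives the shrinkers, and Section 4 compares them with all measurements. Section 5 treats arbitrary rank. Section 6 assembles the thresholds, and Section 7 discusses related work and the cases left open.

We use some standard facts [19]. Neither loss increases when a channel is applied to both arguments. The function $\sqrt F$ is jointly concave, $\sqrt{L^F}$ is a metric, and $L^T\le\sqrt{L^F}$. A vector $p$ is identified with the matrix $\operatorname{diag}(p)$.

## 2 Simultaneous Reduction of State and Estimate

Write $\Delta_k$ for the $k$-th leading principal minor, with $\Delta_0=1$. For almost every $V$, the minor $\Delta_k(V^\dagger\rho V)$ is positive exactly when $k\le\operatorname{rank}\rho$. For these $k$ put
$$
t_k=\Delta_k(V^\dagger\rho V)/\Delta_{k-1}(V^\dagger\rho V),
$$
and put $t_k=0$ for larger $k$.

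**Lemma 1 (Triangular form).** *The estimate (1.1) satisfies $\sqrt{F(\rho,\hat\rho)}\ge\sum_i\sqrt{q_it_i}$.*

*Proof.* Write $V^\dagger\rho V=TT^\dagger$ with $T$ lower triangular and $T_{ii}=\sqrt{t_i}$. Then $\sqrt F=\|\sqrt q\,T\|_1\ge\operatorname{tr}(\sqrt q\,T)$. ∎

Next suppose that $v_1,z_1,\dots,v_r,z_r$ are orthonormal and that $u_i=c_iv_i+s_iz_i$, where $c_i,s_i\ge0$ and $c_i^2+s_i^2=1$. Let $\omega$ be a pure state orthogonal to all these vectors. For $q_i\ge0$ with $\sum q_i\le1$, consider the pair

$$
\rho=\sum_i p_iu_iu_i^\dagger,\qquad \sigma^\circ=\sum_i q_iv_iv_i^\dagger+\Big(1-\sum_i q_i\Big)\omega . \tag{2.1}
$$

The $i$-th block of $\rho-\sigma^\circ$ has trace $p_i-q_i$ and determinant $-p_iq_is_i^2$. The two losses of this pair are therefore

$$
\begin{aligned}
\Lambda^F(q,s)&=1-\Big(\sum_i c_i\sqrt{p_iq_i}\Big)^2,\\
\Lambda^T(q,s)&=\frac12\sum_i\sqrt{(p_i-q_i)^2+4p_iq_is_i^2}+\frac12\Big(1-\sum_i q_i\Big).
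\end{aligned} \tag{2.2}
$$

For either loss, let $\Lambda_*(s)$ be the minimum over all such $q$.

**Lemma 2 (Block form of an arbitrary estimate).** *Let $\rho=UpU^\dagger$, with $U=[u_1\cdots u_r]$ an isometry, and let $r<k\le d-2r$. Let $\sigma$ be any state, and let $Q$ project onto its top $k$ eigenvectors. Suppose that*
$$
G:=U^\dagger(I-Q)U\succeq S^2,\qquad S=\operatorname{diag}(s_i),\quad 0<s_i<1 .
$$
*Then, for either loss,*
$$
L(\rho,\sigma)\ge\Big(1+2\sqrt{r/(k-r)}\Big)^{-2}\Lambda_*(s).
$$

*Proof.* The matrix $W=(I-Q)UG^{-1/2}$ is an isometry, and $C=G^{-1/2}S$ is a contraction. Choose a $d$-by-$r$ isometry $W'$ with range orthogonal to the ranges of $Q$ and $U$. Set
$$
Z=WC+W'(I-C^\dagger C)^{1/2}.
$$
Then $Z^\dagger Z=I$, $QZ=0$ and $Z^\dagger U=S$. Hence the columns $z_i$ of $Z$ and the vectors $v_i=(u_i-s_iz_i)/c_i$ form an orthonormal system.

Let $\Pi_i$ project onto $\operatorname{span}(v_i,z_i)$, and let $\Pi_0=I-\sum_{i\ge1}\Pi_i$. The channel
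$$
\mathcal C(X)=\sum_{i\ge1}\Pi_iX\Pi_i+\operatorname{tr}(\Pi_0X)\,\omega
$$
fixes $\rho$. Write $\sigma=Q\sigma Q+(I-Q)\sigma(I-Q)$, and denote its eigenvalues by $\sigma_1\ge\sigma_2\ge\cdots$. Since $Qz_i=0$, we have $\Pi_iQ\sigma Q\Pi_i=q_iv_iv_i^\dagger$ for some $q_i\ge0$. The second summand of $\sigma$ puts total mass $\tau\le2r\sigma_{k+1}$ in the $r$ planes.

It follows that $\mathcal C(\sigma)$ and the state $\sigma^\circ$ of (2.1) dominate a common positive semidefinite matrix of trace $1-\tau$. Their trace distance is thus at most $\tau$. By joint concavity of $\sqrt F$, their infidelity is at most $2\tau$.

To bound $\tau$, note that
$$
(k-r)\sigma_{k+1}\le\sum_{i>r}\sigma_i\le\operatorname{tr}\sigma(I-UU^\dagger)\le L(\rho,\sigma).
$$
The last step holds for both losses, by monotonicity under the measurement $\{UU^\dagger,I-UU^\dagger\}$. So $\tau\le2rL(\rho,\sigma)/(k-r)$. Monotonicity under $\mathcal C$ and the triangle inequality give
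$$
\Lambda^T_*(s)\le L^T+\tau,\qquad \sqrt{\Lambda_*^F(s)}\le\sqrt{L^F}+\sqrt{2\tau}.
$$
Substituting the bound on $\tau$ proves the lemma. ∎

## 3 Optimal Shrinkage in the Spiked Model

### 3.1 The scalar problem

**Lemma 3 (Optimal eigenvalues).** *Let all $p_i>0$ and $0<s_i<1$. The losses (2.2) have the unique minimizers*
$$
q_i^F=\frac{p_ic_i^2}{\sum_jp_jc_j^2},\qquad\qquad q_i^T=p_i\,(c_i^2-s_i^2+2\kappa c_is_i)_+ ,
$$
*where $\kappa$ is determined by $\sum q_i^T=1$. Moreover:*

1. *$\Lambda_*^F(s)=\sum_ip_is_i^2$.*
2. *If every $s_i$ equals $s_1$, then $\Lambda_*^T(s)=s_1$.*
3. *For either loss, $\Lambda_*(\sqrt a\,s)\ge a\Lambda_*(s)$ when $0<a\le1$.*

*Proof.* The claims about $\Lambda^F$ follow from the Cauchy–Schwarz inequality.

For $\Lambda^T$, put $a_i=p_i(c_i^2-s_i^2)$ and $b_i=2p_ic_is_i$. The $i$-th square root in (2.2) equals $\sqrt{(q_i-a_i)^2+b_i^2}$. It is strictly convex in $q_i$ with slope less than 1, so the minimizer is unique and has $\sum q_i=1$. The slope is the same increasing function of $(q_i-a_i)/b_i$ for each $i$. The Lagrange conditions therefore give $q_i=(a_i+\kappa b_i)_+$.

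The $i$-th square root is at least $s_i(p_i+q_i)$, with equality at $q_i=p_i$. This proves (2). Replacing $s$ by $\sqrt a\,s$ multiplies each square root by at least $\sqrt a$, which proves (3). ∎

With $\kappa=0$, the rule $q^T$ has the form of the nuclear norm shrinker of [1]. The extra term comes from the constraint on the trace.

### 3.2 The law of the empirical eigenvectors

All we need about Keyl's measurement is the law of its outcome [4, 9]. With respect to counting measure on partitions and Haar probability measure on $U(d)$, the density of $(\lambda,V)$ is

$$
P_n(\lambda,V)=f^\lambda g^\lambda\prod_k\Delta_k(V^\dagger\rho V)^{\lambda_k-\lambda_{k+1}}=f^\lambda g^\lambda\prod_it_i^{\lambda_i}. \tag{3.1}
$$

Here $\lambda_{d+1}=0$ and $0^0=1$. The factors $f^\lambda$ and $g^\lambda$ are the dimensions of the irreducible representations of $S_n$ and $U(d)$ indexed by $\lambda$. In terms of $\ell_i=\lambda_i+d-i$,

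$$
f^\lambda=\frac{n!\prod_{i<j}(\ell_i-\ell_j)}{\prod_i\ell_i!},\qquad g^\lambda=\frac{\prod_{i<j}(\ell_i-\ell_j)}{\prod_i(d-i)!}. \tag{3.2}
$$

In particular, $\lambda$ almost surely has at most $\operatorname{rank}\rho$ nonzero parts.

**Lemma 4 (Limiting angles).** *Under [Asy($\gamma$)] and [Spike($p$)], for $i,j\le r$,*
$$
|\langle u_i,v_j\rangle|\to\delta_{ij}c_i\quad\text{in probability},\qquad c_i^2=\frac{p_i}{p_i+\gamma}.
$$

*Proof.* Let $B=(\langle u_i,v_j\rangle)_{i,j\le r}$. When $V$ is Haar distributed and $d\ge2r$, this corner of a unitary matrix has Lebesgue density proportional to $\det(I-B^\dagger B)^{d-2r}$ on the set of contractions [16]. By (3.1), its density given $\lambda$ under Keyl's measurement is proportional to
$$
\det(I-B^\dagger B)^{d-2r}\prod_{k\le r}\Delta_k(B^\dagger pB)^{\lambda_k-\lambda_{k+1}} .
$$
Along any sequence with $\lambda/n\to p$, the $n$-th root of this expression converges uniformly to the continuous function
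$$
\Psi(B)=\det(I-B^\dagger B)^{\gamma}\prod_{k\le r}\Delta_k(B^\dagger pB)^{p_k-p_{k+1}},\qquad p_{r+1}=0 .
$$
By Laplace's method, $B$ concentrates near the maximizers of $\Psi$.

Let $x_i$ be the squared norm of the $i$-th column of $B$. The Cauchy–Binet formula and Hadamard's inequality give
$$
\Delta_k(B^\dagger pB)\le p_1\cdots p_k\,\Delta_k(B^\dagger B)\le\prod_{i\le k}p_ix_i,\qquad \det(I-B^\dagger B)\le\prod_i(1-x_i).
$$
Thus $\Psi(B)\le\prod_i(p_ix_i)^{p_i}(1-x_i)^\gamma$. The right side is largest only at $x_i=c_i^2$, and $B=\operatorname{diag}(c_i)$ attains that value.

At any maximizer, then, all these inequalities are equalities. Since the $p_i$ are distinct, equality in the Cauchy–Binet step for every $k$ makes $B$ upper triangular. Equality in Hadamard's inequality makes its columns orthogonal. So $B$ is diagonal, with $|B_{ii}|=c_i$. ∎

**Theorem 1 (Asymptotic loss of the optimal shrinkers).** *Assume [Asy($\gamma$)] and [Spike($p$)], and put $s_i^2=\gamma/(p_i+\gamma)$. For each of the two losses, the corresponding estimator (1.2) satisfies $L(\rho,\hat\rho)\to\Lambda_*(s)$ in probability.*

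*Proof.* The weights (1.2) are those of Lemma 3, with $\lambda/n$ and $d/n$ in place of $p$ and $\gamma$. They vanish for $i>r$, and they converge to the minimizer in Lemma 3. By Lemma 4, after a change of phases the Gram matrix of $u_1,v_1,\dots,u_r,v_r$ converges to that of the configuration (2.1). Both losses are continuous functions of the weights and this Gram matrix. ∎

The same argument shows that Keyl's weights have limiting fidelity $(\sum p_ic_i)^2$. For $r\ge2$ this is strictly less than the optimal value $\sum p_ic_i^2$.

## 4 Optimality Among All Measurements

Another measurement might produce better eigenvectors than Keyl's. We now rule this out whenever $r=o(d)$. The starting point is a fact about pure states, whose case $k=1$ goes back to Hayashi [2].

**Lemma 5.** *Let $u$ be uniform on the unit sphere of $\mathbb C^m$, and let $1\le k<m$. Suppose a measurement of $u^{\otimes j}$ returns a subspace $\mathcal W$ of dimension at most $k$. Then, for all $x$,*
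$$
\Pr\big(\operatorname{dist}(u,\mathcal W)^2\le x\big)\le\Pr\big(\mathrm{Beta}(m-k,\,k+j)\le x\big).
$$

*Proof.* Enlarge $\mathcal W$ to dimension $k$. For fixed $\mathcal W$, the variable $y=\operatorname{dist}(u,\mathcal W)^2$ has law $\mathrm{Beta}(m-k,k)$. Consider the operator
$$
\Omega_{\mathcal W}=\int\mathbf 1\{y\le x\}\,(uu^\dagger)^{\otimes j}\,du
$$
on $\mathrm{Sym}^j\mathbb C^m$, and let $N$ be the dimension of this space. The operator commutes with $U(\mathcal W)\times U(\mathcal W^\perp)$. It is therefore scalar on each of the inequivalent irreducible summands $\mathrm{Sym}^{j-b}\mathcal W\otimes\mathrm{Sym}^b\mathcal W^\perp$, $0\le b\le j$.

The component of $u^{\otimes j}$ in the $b$-th summand has squared norm $\binom jb y^b(1-y)^{j-b}$. When $x=1$ the operator equals $I/N$. Hence the $b$-th scalar is
$$
N^{-1}\Pr\big(\mathrm{Beta}(m-k+b,\,k+j-b)\le x\big),
$$
which is largest at $b=0$. For a POVM $M$ on the symmetric subspace, the probability to be bounded is $\int\operatorname{tr}(\Omega_{\mathcal W}M(d\mathcal W))$. Since $M$ has total trace $N$, the lemma follows. ∎

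**Theorem 2 (Optimality among all measurements).** *Let $d\to\infty$ and $r/d\to0$. Let $n\ge1$ and the spectrum $p_1,\dots,p_r>0$ vary arbitrarily with $d$, and put $s_i^2=d/(d+np_i)$. Let $\rho=UpU^\dagger$, with $U$ a Haar distributed isometry. For either loss, any sequence of estimators (which may depend on $p$), and any fixed $\eta>0$,*
$$
\Pr\big(L(\rho,\sigma)\ge(1-\eta)\Lambda_*(s)\big)\to1 .
$$

*Proof.* Take $k=\lceil\sqrt{rd}\,\rceil$, so that $r/k\to0$ and $k/d\to0$. Define $Q$, $G$ and $S$ as in Lemma 2. By Lemma 2 and Lemma 3(3), it suffices to prove, for each fixed $\theta\in(0,1/10)$, that

$$
\Pr\big(G\succeq(1-6\theta)S^2\big)\to1. \tag{4.1}
$$

*Step 1: one direction.* Fix a unit vector $\alpha\in\mathbb C^r$. Put
$$
u=U\alpha,\qquad U'=U(I-\alpha\alpha^\dagger),\qquad \pi=\alpha^\dagger p\alpha .
$$
We help the experimenter in two ways. We reveal $U'$, and we replace each copy of $\rho$ by its purification
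$$
X=U\sqrt p=U'\sqrt p+u\,\alpha^\dagger\sqrt p\ \in\ \mathbb C^d\otimes\mathbb C^r .
$$
Given $U'$, the vector $u$ is uniform on the unit sphere of $\mathcal H=(\operatorname{range}U')^\perp$, which has dimension $m=d-r+1$. The first summand of $X$ is known. The second is orthogonal to it, and is $\sqrt\pi$ times the image of $u$ under a known isometry.

Let $\mathcal W$ be the projection of $\operatorname{range}Q$ onto $\mathcal H$. The quantity $\operatorname{dist}(u,\mathcal W)$ does not depend on the phase of $u$. To find its law, we may therefore average the state $X^{\otimes n}$ over that phase. This removes the cross terms between components containing different numbers of factors $u$. What remains is a mixture, over $j\sim\mathrm{Binomial}(n,\pi)$, of known isometric images of $u^{\otimes j}$. Lemma 5 applies for each $j$.

Below, $c>0$ depends only on $\theta$. By Bernstein's inequality, $j\le n\pi+\theta(n\pi+d)$ except with probability $e^{-cd}$. A $\mathrm{Beta}(m-k,k+j)$ variable is a ratio of Gamma variables with shapes $m-k$ and $m+j$. Each of these lies within a factor $1\pm\theta$ of its mean, except with probability $e^{-cd}$. Since $m-k\sim d$, for large $d$ we obtain
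$$
\operatorname{dist}(u,\mathcal W)^2\ge(1-4\theta)\frac{d}{d+n\pi}
$$
with probability at least $1-3e^{-cd}$.

The left side is the squared distance from $u$ to $\operatorname{range}Q+\operatorname{range}U'$. Also $(d+n\pi)/d=\alpha^\dagger S^{-2}\alpha$. The inequality can thus be written

$$
\min\{\beta^\dagger G\beta:\ \alpha^\dagger\beta=1\}\ \ge\ \frac{1-4\theta}{\alpha^\dagger S^{-2}\alpha}. \tag{4.2}
$$

By homogeneity, (4.2) holds with the same probability for any fixed $\alpha\neq0$.

*Step 2: all directions.* Take a $\theta$-net of the unit sphere of $\mathbb C^r$ with at most $(3/\theta)^{2r}=e^{o(d)}$ points. With probability tending to one, (4.2) holds for every $\alpha=Sy$ with $y$ in the net.

These vectors span $\mathbb C^r$, so $G$ is then invertible, and the left side of (4.2) equals $1/(\alpha^\dagger G^{-1}\alpha)$. Hence $y^\dagger SG^{-1}Sy\le(1-4\theta)^{-1}$ on the net. The usual net estimate gives
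$$
\|SG^{-1}S\|\le(1-2\theta)^{-1}(1-4\theta)^{-1}\le(1-6\theta)^{-1},
$$
which is (4.1). ∎

## 5 Beyond Low Rank

When $r$ is comparable to $d$, the block form is no longer available, and we use Lemma 1 instead. Throughout this section $1\le r\le d$ is arbitrary. Put
$$
Y=\sum_{i\le r}\sqrt{\ell_it_i}.
$$
Lemma 1 shows that the estimator (1.5) satisfies

$$
F(\rho,\hat\rho)\ge \frac{Y^2}{n+K}. \tag{5.1}
$$

### 5.1 A finite-sample risk bound

**Theorem 3 (Risk at every sample size).** *For all $n\ge1$ and $1\le r\le d$, there is an estimator such that every state of rank at most $r$ satisfies*
$$
\mathbb E\,L^F(\rho,\hat\rho)\le\frac D{2n+D}.
$$

*Proof.* By (3.1) and (3.2),
$$
\sqrt{P_n(\lambda,V)}=\frac{f^\lambda}{\sqrt{n!}}\prod_i\Big(\frac{\ell_i!\,t_i^{\lambda_i}}{(d-i)!}\Big)^{1/2}.
$$
The branching rule says that $f^\lambda=\sum_if^{\lambda-e_i}$, summed over those $i$ for which $\lambda-e_i$ is a partition. It gives the exact identity

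$$
\sqrt{n\,P_n(\lambda,V)}=\sum_i\sqrt{\ell_it_i}\;\sqrt{P_{n-1}(\lambda-e_i,V)}. \tag{5.2}
$$

Multiply by $\sqrt{P_n(\lambda,V)}$, sum over $\lambda$ and integrate over $V$. The left side becomes $\sqrt n$. On the right, apply Cauchy–Schwarz in $(\lambda,i,V)$ with weights $\sqrt{\ell_it_i}$. In the second factor substitute $\lambda-e_i$ as the summation variable. The result is

$$
n\le\mathbb E_n\Big[\sum_{i\le r}\sqrt{\ell_it_i}\Big]\cdot\mathbb E_{n-1}\Big[\sum_{i\le r}\sqrt{(\ell_i+1)t_i}\Big], \tag{5.3}
$$

where the subscript is the number of copies measured.

Let $\hat\rho_1$ be the estimator (1.5). Let $\hat\rho_2$ measure only $n-1$ copies and use $q_i=(\ell_i+1)/(n+K+r-1)$ for $i\le r$. These weights also sum to one. Put $a_j=\mathbb E\sqrt{F(\rho,\hat\rho_j)}$. By Lemma 1 and (5.3),
$$
a_1a_2\ge\frac n{\sqrt{(n+K)(n+K+r-1)}}\ge\frac{2n}{2n+2K+r-1}=\frac{2n}{2n+D}.
$$
Choose between the two estimators by a fair coin. Then $\mathbb EF\ge(a_1^2+a_2^2)/2\ge a_1a_2$. ∎

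### 5.2 Concentration of the loss

A threshold requires a tail bound as well. We obtain one by removing a fixed fraction of every row of $\lambda$, where (5.2) removed a single box.

**Proposition 1.** *There is an absolute constant $C$ with the following property. For all $n,d,r$, all $0<\eta\le1$ and every state of rank at most $r$, the estimator (1.5) satisfies*
$$
\Pr\Big(F<\frac n{n+K}\,e^{-\eta K/n}\Big)\le C\Big(\frac{16d}\eta\Big)^{2r}e^{-\eta^2K/8}.
$$

Since $K\ge r(d-1)/2$, the right side tends to zero for fixed $\eta$ as $d\to\infty$, uniformly in $r$ and $n$.

*Proof.* Put $\theta=\eta/4$ and $a=1-\theta$. Given a partition $\lambda$ of $n$ with at most $r$ nonzero parts, define
$$
\mu_i=\lfloor a\lambda_i\rfloor,\qquad m_i=\lambda_i-\mu_i=\lceil\theta\lambda_i\rceil,\qquad h=\sum_im_i\in[\theta n,\theta n+r).
$$
Then $\mu$ is a partition of $n-h$. By (3.1) and (3.2),
$$
P_n(\lambda,V)=\binom n\lambda\,\Phi(\lambda)\prod_it_i^{\lambda_i},\qquad 
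\Phi(\lambda)=\prod_{i\le r}\prod_{c=1}^{d-i}\frac{(\lambda_i-\lambda_{i+c}+c)^2}{c\,(\lambda_i+c)},
$$
where $\binom n\lambda$ is the multinomial coefficient. We compare each factor with its counterpart in $P_{n-h}(\mu,V)$. Empty rows contribute a factor 1, so products over $i$ below are restricted to $\lambda_i>0$.

*The factor $\Phi$.* Put $g=\lambda_i-\lambda_{i+c}\in[0,\lambda_i]$. Then
$$
\mu_i-\mu_{i+c}+c\ge(ag-1)_++c\ge\frac{c}{c+1}(ag+c),\qquad \frac{g+c}{ag+c}\le\frac{\lambda_i+c}{a\lambda_i+c}.
$$
Also $\mu_i\le a\lambda_i$. The $(i,c)$ factor of $\Phi(\lambda)/\Phi(\mu)$ is therefore at most
$$
\Big(1+\frac1c\Big)^2\frac{\lambda_i+c}{a\lambda_i+c}\le\Big(1+\frac1c\Big)^2\exp\Big(\frac\theta a\cdot\frac{\lambda_i}{\lambda_i+c}\Big).
$$
Now use $\theta/a\le\theta+2\theta^2$, $\theta\lambda_i\le m_i$, and
$$
\sum_{c=1}^{d-i}\frac1{\lambda_i+c}\le\log\frac{\ell_i}{\lambda_i}\le\frac{d-i}{\lambda_i}.
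$$
These give

$$
\frac{\Phi(\lambda)}{\Phi(\mu)}\le d^{2r}e^{2\theta^2K}\prod_i\Big(\frac{\ell_i}{\lambda_i}\Big)^{m_i}. \tag{5.4}
$$

*The multinomial coefficient.* Write $\psi(j;x)=e^{-x}x^j/j!$. Direct substitution gives the identity in

$$
\frac{\binom n\lambda}{\binom{n-h}\mu}\prod_i\Big(\frac{\lambda_i}n\Big)^{m_i}
=\frac{\psi(n-h;an)}{\psi(n;n)}\prod_i\frac{\psi(\lambda_i;\lambda_i)}{\psi(\mu_i;a\lambda_i)}\le C. \tag{5.5}
$$

For the inequality, note that $\mu_i$ is a mode of the Poisson law with mean $a\lambda_i$. The largest Poisson probability is nonincreasing in the mean, by convolution. So each factor in the last product is at most 1. The remaining ratio is bounded by Stirling's formula, since $a\ge3/4$.

*Combining the factors.* By (5.4) and (5.5),
$$
P_n(\lambda,V)\le Cd^{2r}e^{2\theta^2K}\,P_{n-h}(\mu,V)\prod_i\Big(\frac{\sqrt{n\ell_it_i}}{\lambda_i}\Big)^{2m_i}.
$$
The arithmetic–geometric mean inequality with weights $m_i/h$, followed by $h\ge\theta n$, gives
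$$
\prod_i\Big(\frac{\sqrt{n\ell_it_i}}{\lambda_i}\Big)^{m_i}
\le\Big(\frac{\sqrt n\,Y}{h}\Big)^{h}\prod_i\Big(\frac{m_i}{\lambda_i}\Big)^{m_i}
\le\Big(\frac Y{\sqrt n}\Big)^h\prod_i\Big(\frac{m_i}{\theta\lambda_i}\Big)^{m_i}.
$$
In the last product, a factor with $m_i=1$ is at most $1/\theta$. A factor with $m_i\ge2$ is at most $(m_i/(m_i-1))^{m_i}\le4$. The product is thus at most $(2/\theta)^r$.

On the event $Y^2<ne^{-\eta K/n}$ we have $(Y^2/n)^h\le e^{-\theta\eta K}$. On this event, therefore,
$$
P_n(\lambda,V)\le C(2d/\theta)^{2r}e^{(2\theta^2-\theta\eta)K}P_{n-h}(\mu,V).
$$
Each $\mu$ arises from at most $2^r$ partitions $\lambda$, the integer $h$ takes at most $r$ values, and each $P_{n-h}$ has total mass one. Summing over $\lambda$ and integrating over $V$ therefore costs a factor of at most $r2^r\le4^r$. The proposition follows from (5.1) and $\theta=\eta/4$. ∎

### 5.3 A matching converse

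**Proposition 2.** *Fix $\eta\in(0,1)$. Let $d\to\infty$ and $\varepsilon\to0$, with $n\le(1-\eta)K/\varepsilon$. Put $\beta=32/\eta$, and let*
$$
p_i\propto e^{-2\beta i/r}\quad(i\le r),\qquad p_i=0\quad(i>r).
$$
*If $\rho=UpU^\dagger$ with $U$ Haar distributed on $U(d)$, then every sequence of estimators satisfies $\Pr(L^F\le\varepsilon)\to0$.*

*Proof.* An estimator may ignore copies, so we can assume $n=\lfloor(1-\eta)K/\varepsilon\rfloor$. Write the POVM as $M_x\,\nu(dx)$ for a finite measure $\nu$, and let $\sigma_x$ be the estimate. Define
$$
R=p^{\otimes n},\qquad \tilde M=(U^\dagger)^{\otimes n}M_xU^{\otimes n},\qquad f=\operatorname{tr}(\tilde MR),\qquad A=U^\dagger\sqrt{\sigma_x}\,U .
$$
The joint law of $(x,U)$ is $f\,\nu(dx)\,dU$. We work with
$$
H=1-\sum_i\sqrt{p_i}\,A_{ii}=\tfrac12\|A-\sqrt p\|_2^2 .
$$
Hölder's inequality gives $\|\sqrt\rho\sqrt\sigma\|_1\le\|\rho^{1/4}\sigma^{1/4}\|_2$, that is, $F\le\operatorname{tr}\sqrt\rho\sqrt\sigma$. Hence $H\le L^F$, and it suffices to show that $\Pr(H\le\varepsilon)\to0$.

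Let $\chi:\mathbb R\to[0,1]$ be smooth and nonincreasing, equal to 1 up to $\varepsilon$ and to 0 from $(1+\eta/2)\varepsilon$ on. Choose it with $|\chi'|\le C_\eta/\varepsilon$ and $|\chi''|\le C_\eta/\varepsilon^2$. Below, $\chi$ and its derivatives are evaluated at $H$.

*Step 1: an information inequality for one rotation.* Fix a pair $i<j$ with $i\le r$. There are $K$ such pairs. Write $E=e_ie_j^\dagger=E_1+\mathrm iE_2$, with $E_1,E_2$ anti-Hermitian. Let $\partial_1,\partial_2$ be the derivatives along $Ue^{tE_1}$ and $Ue^{tE_2}$. Put $\partial=\partial_1+\mathrm i\partial_2$ and $\bar\partial=\partial_1-\mathrm i\partial_2$. By invariance of Haar measure, both can be integrated by parts.

Let $J$ and $N_i$ be the sums of $E$ and $e_ie_i^\dagger$ over the $n$ tensor factors, and put $z=p_j/p_i\in[0,1]$. Then
$$
\partial\tilde M=[\tilde M,J],\qquad\bar\partial\tilde M=-[\tilde M,J^\dagger],\qquad JR=zRJ,\qquad[J,J^\dagger]=N_i-N_j .
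$$
It follows that
$$
\partial f=-(1-z)\operatorname{tr}(\tilde MRJ),\qquad 
\bar\partial\partial f=\Gamma-(1-z)\operatorname{tr}\big(\tilde MR(N_i-N_j)\big),
$$
where $\Gamma=(1-z)^2\operatorname{tr}(\tilde MJ^\dagger RJ)\ge0$. Cauchy–Schwarz for the trace inner product gives $|\partial f|^2\le f\,\Gamma$. The matrices $RN_i$ and $RN_j$ are positive semidefinite. Hence, for every complex number $g$,

$$
2\operatorname{Re}(g\,\partial f)-|g|^2f\ \le\ \Gamma\ \le\ \bar\partial\partial f+\operatorname{tr}(\tilde MRN_i). \tag{5.6}
$$

*Step 2: integration against the cutoff.* Put
$$
w_{ij}=1-\sqrt{p_j/p_i}\in[0,1],\qquad b_{ij}=(A_{ii}-A_{jj})/\sqrt{p_i}.
$$
From $\partial A=[A,E]$ we get
$$
\partial A_{ij}=\sqrt{p_i}\,b_{ij},\qquad\partial H=\sqrt{p_i}\,w_{ij}A_{ji},\qquad\bar\partial H=\sqrt{p_i}\,w_{ij}A_{ij}.
$$
Consequently
$$
\partial(\chi A_{ij})=\sqrt{p_i}\,\big(\chi b_{ij}+\chi'w_{ij}|A_{ij}|^2\big),\qquad
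\partial\bar\partial\chi=p_i\big(\chi''w_{ij}^2|A_{ij}|^2+\chi'w_{ij}b_{ij}\big).
$$
The operator $N_i$ commutes with $R$ and has the $\mathrm{Binomial}(n,p_i)$ law in the state $R$. Thus
$$
\iint\chi\operatorname{tr}(\tilde MRN_i)\,d\nu\,dU\le np_i\,\mathbb E\chi+\operatorname{tr}\big(R\,|N_i-np_i|\big)\le np_i\,\mathbb E\chi+\sqrt{np_i}.
$$

Take $g=-n\sqrt{p_i}\,A_{ij}$ in (5.6). Multiply by $\chi/(np_i)$, integrate by parts, and sum over the $K$ pairs. Since $\sum|A_{ij}|^2\le H$, we obtain

$$
\mathbb E\Big[\chi\Big(2\sum b_{ij}-nH-K\Big)\Big]\le\frac K{\sqrt{np_r}}+\mathbb E\Big[\Big(2|\chi'|+\frac{|\chi''|}n\Big)H\Big]+\frac1n\,\mathbb E\Big[\chi'\sum w_{ij}b_{ij}\Big]. \tag{5.7}
$$

*Step 3: the spread spectrum.* We have $p_r\ge e^{-2\beta}/r$, and $r^2\le rd\le4K$ for $d\ge2$. Summing a geometric series gives
$$
\sum(1-w_{ij})\le r\sum_{c\ge1}e^{-\beta c/r}\le\frac{r^2}\beta\le\frac{\eta K}8 .
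$$
Put $\xi_i=A_{ii}-\sqrt{p_i}$, so that $\sum_{i\le d}\xi_i^2\le2H$. On the event $H\le(1+\eta/2)\varepsilon$,
$$
\sum|b_{ij}-w_{ij}|\le p_r^{-1/2}\sum\big(|\xi_i|+|\xi_j|\big)\le2e^\beta rd\sqrt{2H}=o(K).
$$

On this event $\sum w_{ij}b_{ij}\ge(1-\eta/4-o(1))K\ge0$. As $\chi'\le0$, the last term of (5.7) is nonpositive. The middle term is $O(1+1/(n\varepsilon))=O(1)$. The first term is $o(K)$, because $np_r\to\infty$.

On the same event $nH\le(1-\eta/2)K$, and so
$$
2\sum b_{ij}-nH-K\ge\big(\eta/4-o(1)\big)K .
$$
Inequality (5.7) now reads $(\eta/4-o(1))K\,\mathbb E\chi\le o(K)$. Hence $\Pr(H\le\varepsilon)\le\mathbb E\chi\to0$. ∎

## 6 The Sample Size Thresholds

**Theorem 4 (Sharp sample complexity).** *Fix $\delta,\varepsilon_0\in(0,1)$. Let $d\to\infty$, with $r\in\{1,\dots,d\}$ and $\varepsilon\in(0,\varepsilon_0]$ depending on $d$.*

*(a) If $\varepsilon\to0$ or $r/d\to0$, then*
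$$
n^F=(1+o(1))\,\frac{r(2d-r)}2\cdot\frac{1-\varepsilon}\varepsilon .
$$

*(b) If $r/d\to0$, then*
$$
n^T=(1+o(1))\,rd\cdot\frac{1-\varepsilon^2}{\varepsilon^2}.
$$

*The estimator (1.5) attains both thresholds.*

*Proof.* Note that $K\sim r(2d-r)/2$ uniformly in $r$, and that $K\sim rd$ when $r/d\to0$. Fix $\eta\in(0,1)$.

*Sufficiency.* Let $n\ge(1+\eta)K(1-\varepsilon)/\varepsilon$, and put $y=K/n\le\varepsilon_0/(1-\varepsilon_0)$. Choose $\eta'\in(0,1]$ so that $(1+y)e^{\eta'y}\le1+(1+\eta)y$ throughout this range of $y$. Apply Proposition 1 with $\eta'$. With probability tending to one, uniformly in $\rho$,
$$
1/F\le1+(1+\eta)y\le1/(1-\varepsilon).
$$
So $L^F\le\varepsilon$. For (b), replace $\varepsilon$ by $\varepsilon^2$ and use $L^T\le\sqrt{L^F}$.

*Necessity.* If $\varepsilon\to0$, the lower bound in (a) is Proposition 2. If $r/d\to0$, apply Theorem 2 with $p_i=1/r$. By Lemma 3,
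$$
\Lambda_*^F=\frac{rd}{rd+n},\qquad\Lambda^T_*=\sqrt{\frac{rd}{rd+n}} .
$$
When $n\le(1-\eta)rd(1-\varepsilon)/\varepsilon$, we have $\Lambda_*^F\ge\varepsilon/(1-\eta(1-\varepsilon_0))$. This exceeds $\varepsilon$ by a fixed factor, so $\Pr(L^F\le\varepsilon)\to0$. The same computation with $\varepsilon^2$ handles $L^T$.

In each case the success probability tends to zero on average over $U$, and hence for some sequence of states. ∎

Proposition 2 and Theorem 2 also show that Theorem 3 is asymptotically exact. If $d\to\infty$ and either $n/(rd)\to\infty$ or $r/d\to0$, the minimax expected infidelity is $(1+o(1))D/(2n+D)$.

## 7 Discussion

The closest earlier upper bound comes from Pelecanos, Spilecki, Tang and Wright [13]. They convert $\rho^{\otimes n}$ into copies of a random purification in dimension $rd$. Followed by Hayashi's measurement, their reduction guarantees $\mathbb EL^F\le(rd-1)/(n+rd)$. It already yields the sufficiency half of Theorem 4 when $r=o(d)$. In that range the new results are the matching converses and the optimal shrinkers. When $r$ is proportional to $d$, Theorem 4 improves on their guarantee by the factor $1-r/(2d)$, and shows that no further improvement is possible as $\varepsilon\to0$.

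The closest lower bounds are those of Yuen [10] and of Scharnhorst, Spilecki and Wright [11], which determine the order of magnitude. The latter also use $2$-by-$2$ blocks, through Jordan's lemma for pairs of projectors.

In fixed dimension, Grootveld, Maloney, Pollack and Wu [14] proved that Keyl's protocol has the optimal large-deviation rate among covariant protocols, and in [15] they relate this rate to sample complexity. Theorems 2 and 4 give a different, high-dimensional sense in which the measurement is optimal. For qubits, Theorem 3 gives $3/(2n+3)$. This agrees to first order with the upper bound $3/(2n)$ of Acharya and Guţă [6], whose lower bound is $5/(4n)$.

Several tools used here are borrowed. The block reduction and the loss-dependent choice of eigenvalues are from [1]. The analysis of Keyl's measurement through principal minors is due to [4, 9]. Its eigenvalues were modified before in [12], with the different aim of unbiasedness. Proposition 2 is a localized form of the van Trees argument, used in quantum estimation by Gill and Massar [17]. Its Cauchy–Schwarz step is the right logarithmic derivative bound of Yuen and Lax [18].

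Two cases with $r$ proportional to $d$ are not settled here: infidelity at fixed $\varepsilon$, and trace distance. Proposition 1 gives the upper bounds $(1+o(1))K(1-\varepsilon)/\varepsilon$ and $(1+o(1))K(1-\varepsilon^2)/\varepsilon^2$ for them, and we do not claim that these are sharp. We have also counted only copies, and make no claim about the number of gates.
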